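\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[itemize]{noitemsep,topsep=2pt,leftmargin=32pt}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
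\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Id}{Id}

\title{An infinite-dimensional version of the Lie--Schur Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed group of diffeomorphisms of a closed manifold with transitive Lie algebra is real analytic: for a suitable analytic structure, unique up to the group itself, its analytic elements are dense. As a consequence, every geometric structure on a closed manifold with a transitive family of infinitesimal automorphisms is real analytic, whether or not it is of finite type.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of transitive groups of transformations that need not be locally compact. Let $M$ be a closed connected smooth manifold and $G$ a closed subgroup of $\Diff^\infty(M)$. The \emph{Lie algebra} of $G$ is the space $\fg$ of smooth vector fields whose flows lie in $G$. We call it \emph{transitive} if it spans every tangent space. This happens exactly when any point can be carried to any other by a smooth isotopy contained in $G$ (Lemma \ref{liealg}). In particular, it happens if $G$ contains the image of a connected Lie group, of finite or infinite dimension, that acts smoothly and transitively. Our main result is the following.

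\begin{thmint}\label{A}
Let $G$ be a closed subgroup of $\Diff^\infty(M)$ with transitive Lie algebra $\fg$. Then $M$ has a real analytic structure, compatible with its smooth structure, for which the analytic diffeomorphisms in $G$ are dense in $G$ and the analytic vector fields in $\fg$ are dense in $\fg$, in the $\cC^\infty$-topology. Any two such structures are isomorphic by means of elements of $G$ arbitrarily close to the identity.
\end{thmint}

Density is the most one can ask for, as the case $G=\Diff^\infty(M)$ shows. Theorem \ref{A} extends to infinite-dimensional groups a classical theorem, announced by Lie and proved by Schur \cite{Sch}:
\begin{itemize}
\item[(LS)] \emph{A transitive transformation group that depends on finitely many parameters, and whose defining functions have suitable derivatives of the first and second order, becomes analytic after a change of variables and parameters.}
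\end{itemize}
Hilbert recalls (LS) in the statement of his fifth problem \cite{Hil}, just after asking whether differentiability can be dispensed with. He then adds that the corresponding question for infinite groups is also of interest.

\smallskip
The later work on this problem deals mainly with locally compact groups. Gleason, Montgomery and Zippin \cite{Gle,MZ} proved that
\begin{itemize}
\item[(H5)] \emph{Every locally Euclidean topological group is a Lie group.}
\end{itemize}
Goldbring \cite{Go} extended (H5) to local groups, and a recent preprint \cite{OAI} gives a proof of the Hilbert--Smith conjecture on locally compact groups acting on manifolds. On the geometric side, Pediconi \cite{Ped} used Goldbring's theorem to prove a local version of the Myers--Steenrod Theorem \cite{MS}. He deduced that a locally homogeneous $\cC^1$-metric is analytic if it has a locally compact, effective and transitive local group of isometries. Lebedeva and Nepechiy \cite{LN} then obtained:
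\begin{itemize}
\item[(R)] \emph{Every locally homogeneous $\cC^0$-Riemannian manifold is isometric to a smooth, and hence to an analytic, Riemannian manifold.}
\end{itemize}
In all these results analyticity comes from a finite-dimensional Lie group, whose exponential map supplies the coordinates.

For infinite groups no such coordinates are available. Cartan's theory takes analyticity as a hypothesis, and the smooth category is really different: starting from Lewy's unsolvable equation, Guillemin and Sternberg \cite{GS} found a smooth geometric structure that is formally, but not locally, equivalent to an analytic homogeneous one. Positive results are known for special classes. Malgrange \cite{Mal} treated the local equivalence problem for elliptic Lie equations, whose global solutions on a closed manifold form a finite-dimensional space. For $G=\Diff^\infty(M)$, Theorem \ref{A} goes back to Whitney and Grauert \cite{Wh,Gr}. For a symplectic form, the existence and uniqueness of the analytic structure are due to Kutzschebauch and Loose \cite{KL}. We know of no earlier result that applies to arbitrary transitive groups, even on closed manifolds.

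\smallskip
As in (LS), a few derivatives are enough to produce the analytic structure. Throughout the paper $\alpha\in(0,1)$ is fixed.

\begin{thmint}\label{B}
Let $2\le k\le\infty$ and let $G$ be a closed subgroup of $\Diff^{k-1}(M)$. Suppose that $G$ contains the flows of a family of $\cC^{k,\alpha}$-vector fields that span every tangent space. Then $M$ has a real analytic structure, $\cC^{k+1,\alpha}$-compatible with its smooth structure, for which $G$ contains the flows of a family of analytic vector fields that span every tangent space.
\end{thmint}

With $k=2$, this applies to the $\cC^1$-elements of any closed group of homeomorphisms that contains such flows. It also shows that homogeneity forces analyticity for all geometric structures, and not only for rigid ones such as metrics. By a geometric structure of order $r$ we mean a section of a bundle associated with the $r$-th order frame bundle. Tensor fields, distributions, CR structures, connections and differential operators are examples.

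\begin{thmint}\label{C}
Let $\sigma$ be a geometric structure of order $r\ge1$ on $M$ and let $r+1\le k\le\infty$. Suppose that $\sigma$ is invariant under the flows of a family of $\cC^{k,\alpha}$-vector fields that span every tangent space. Then $\sigma$ is real analytic for some analytic structure that is $\cC^{k+1,\alpha}$-compatible with the smooth structure of $M$.
\end{thmint}

These theorems have consequences in which analyticity does not appear. For instance, every smooth CR structure on a closed manifold with a transitive algebra of infinitesimal automorphisms is locally embeddable, whatever its codimension and its Levi form (Corollary \ref{smooth}).

\smallskip
The proofs rest on the following evolution equation for a tuple of vector fields $X_1,\dots,X_N$ that span $TM$:
\begin{equation}\label{YM}
\p_tX_j=\sum_{i=1}^N\,[X_i,[X_i,X_j]] .
\end{equation}
It involves only Lie brackets, and we show that it can be solved inside the Lie algebra of any closed group. It is also parabolic modulo diffeomorphisms, so it makes the tuple analytic in suitable coordinates. Formally, \eqref{YM} is the Yang--Mills heat flow for constant connections with values in an algebra of vector fields; Mason and Newman \cite{MN} used its stationary solutions in relativity. Our gauge fixing is modeled on that of DeTurck, Donaldson and Hamilton \cite{DT,Do,Ham}. That a geometric flow creates an analytic structure is known from Bando's work on the Ricci flow \cite{Ba}. The linear smoothing operators we use are those of G\aa rding and Nelson \cite{Ga,Ne}.

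Two things are not proved here. First, compactness is used to solve \eqref{YM}, and we do not know whether the purely local version of Theorem \ref{C} holds. Second, we do not know whether a closed subgroup of $\Diff^\infty(M)$ that merely acts transitively must have a transitive Lie algebra. In particular, our results do not contain (R).

\smallskip
Section \ref{par} recalls the facts we need on parabolic systems, and Section \ref{groups} studies spaces of vector fields invariant under a transitive group. In Section \ref{flow} we construct the flow. Theorems \ref{A} and \ref{B} are proved in Section \ref{proofAB}. Theorem \ref{C} and the applications are in Section \ref{proofC}.

\section{Parabolic systems}\label{par}

\subsection{Notation}

Let $m=\dim M$. We agree that $\cC^{\infty,\alpha}=\cC^\infty$ and $\infty\pm1=\infty$. An \emph{analytic structure} is a maximal real analytic atlas. It is \emph{$\cC^{l,\alpha}$-compatible} if its transition maps with the smooth atlas are $\cC^{l,\alpha}$-diffeomorphisms, and \emph{compatible} if they are smooth. By \cite{Wh,Gr} we can fix a compatible analytic structure $\cA_o$ and an $\cA_o$-analytic Riemannian metric. Its Levi-Civita connection is $\nabla$, and it is used to define all norms.

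A tuple $X=(X_1,\dots,X_N)$ of vector fields is \emph{spanning} if its values span $T_xM$ for every $x$. We write $\exp(sY)$ for the flow of a vector field $Y$, and set
$$\Phi^X_s:=\exp(s_1X_1)\circ\dots\circ\exp(s_NX_N),\qquad s\in\bR^N .$$
If $X$ is spanning, then $s\mapsto\Phi^X_s(x)$ is a submersion near $s=0$ for every $x$. The \emph{velocity} of an isotopy $g_t$ is the time-dependent vector field $(\p_tg_t)\circ g_t^{-1}$.

For $0<T\le1$, let $\cP^l_T$ be the parabolic H\"older space $\cC^{l+\alpha,(l+\alpha)/2}$ of sections of a given vector bundle over $M\times[0,T]$, with the norm of \cite{LSU}. Thus $\cP^\infty_T$ consists of the smooth sections. We put $|u|_T:=\|u\|_{\cP^0_T}+\|\nabla u\|_{\cP^0_T}$. It follows from the definitions that
\begin{equation}\label{interp}
|u|_T\le C\,T^{\alpha/2}\|u\|_{\cP^2_T}\qquad\text{if }u(0)=0,
\end{equation}
with $C$ independent of $T$.

\subsection{Existence and analyticity}

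We consider systems for a section $u$ of a vector bundle which, in local coordinates, read
\begin{equation}\label{sys}
\p_tu=A^{ab}(t,x,u)\,\p_a\p_bu+F(t,x,u,\p u).
\end{equation}
Such a system is \emph{strongly parabolic} along $u$ if $\langle A^{ab}\xi_a\xi_b\,v,v\rangle>0$ for all $\xi\neq0$ and $v\neq0$. We use the Schauder theory for these systems in the following form.

\begin{theorem}[\cite{Ei}, {\cite[Ch.~VII]{LSU}}]\label{schauder}
Let $l\ge0$ be an integer.
\begin{itemize}
\item[i)] Let $\p_t-L$ be a linear strongly parabolic operator with coefficients in $\cP^l_T$. For $f\in\cP^l_T$ and $u_o\in\cC^{l+2,\alpha}$, the problem $\p_tu-Lu=f$, $u(0)=u_o$ has a unique solution in $\cP^2_T$. It satisfies
$$\|u\|_{\cP^{l+2}_T}\le K\big(\|f\|_{\cP^l_T}+\|u_o\|_{\cC^{l+2,\alpha}}\big).$$
If $l=0$ and $L$ does not depend on $t$, then $K$ does not depend on $T\le1$.
\item[ii)] Let $A^{ab}$ and $F$ be smooth in $(u,\p u)$ and, together with all their derivatives in these variables, of class $\cP^l_T$ in $(t,x)$. Let $u_o\in\cC^{l+2,\alpha}$, and let \eqref{sys} be strongly parabolic at $u_o$. Then \eqref{sys} has a solution of class $\cP^2$ with $u(0)=u_o$ for a short time. As long as the system is strongly parabolic along it, this solution is unique and of class $\cP^{l+2}$.
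\end{itemize}
\end{theorem}

The next lemma is a case of a theorem of Friedman \cite{Fr}. We include the short proof by Angenent's parameter trick \cite{An}.

\begin{lemma}\label{analytic}
Let $M$ and the vector bundle carry compatible analytic structures. Suppose that $A^{ab}$ and $F$ are polynomials in $(u,\p u)$ whose coefficients are analytic in $x$ and independent of $t$. If $u\in\cP^2_T$ is a solution along which \eqref{sys} is strongly parabolic, then $u(t)$ is analytic for $0<t\le T$.
\end{lemma}

\begin{proof}
Choose an analytic chart and an analytic trivialization around a point $x_o$, and a cut-off function $\chi$ supported in the chart with $\chi(x_o)=1$. For small $\lambda\in\bR^m$ put $u_\lambda(t,x):=u(t,x+t\chi(x)\lambda)$ in the chart, and $u_\lambda:=u$ outside it. Changing variables in \eqref{sys}, we see that $u_\lambda$ solves a system $\p_tv=P_\lambda(v)$ of the same form. This system is polynomial in $v$ and its derivatives, and its coefficients depend analytically on $\lambda$ as elements of $\cP^0_T$. Hence
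$$(\lambda,v)\longmapsto\big(\p_tv-P_\lambda(v),\,v(0)-u(0)\big)\in\cP^0_T\times\cC^{2,\alpha}$$
is an analytic map near $(0,u)\in\bR^m\times\cP^2_T$. By Theorem \ref{schauder}(i), its differential in $v$ at $(0,u)$ is invertible. The implicit function theorem gives solutions $v_\lambda$ that depend analytically on $\lambda$, and $v_\lambda=u_\lambda$ by uniqueness. So $\lambda\mapsto u(t,x_o+t\lambda)$ is analytic near $0$.
\end{proof}

\section{Groups of transformations}\label{groups}

\subsection{Closed groups and their Lie algebras}

We begin with some standard facts.

\begin{lemma}\label{liealg}
Let $1\le l\le\infty$, let $G$ be a closed subgroup of $\Diff^l(M)$, and let $\fg$ be the set of $\cC^l$-vector fields whose flows lie in $G$. Then $\fg$ is a closed linear subspace of $\cC^l(TM)$. If $l=\infty$, the following also hold.
\begin{itemize}
\item[i)] $\fg$ is a $G$-invariant Lie algebra.
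\item[ii)] A smooth isotopy starting at $\Id$ lies in $G$ if and only if its velocity lies in $\fg$ at all times.
\item[iii)] $\fg$ is transitive if and only if any point can be carried to any other by such an isotopy.
\end{itemize}
\end{lemma}

\begin{proof}
Flows depend continuously on vector fields in the $\cC^l$-topology, and $(\exp(Y/n)\circ\exp(Z/n))^n\to\exp(Y+Z)$ in that topology. This gives the first claim. The identity $\exp(g_*Y)=g\circ\exp(Y)\circ g^{-1}$ shows that $\fg$ is $G$-invariant, and differentiating along flows gives (i). If $g_t$ has velocity $V_t$ and $g_0=\Id$, then
$$\exp(sV_t)=\lim_n\big(g_{t+s/n}\circ g_t^{-1}\big)^n,\qquad g_t=\lim_n\,\exp\big(\tfrac tnV_{(n-1)t/n}\big)\circ\dots\circ\exp\big(\tfrac tnV_0\big)$$
in $\cC^\infty$. These formulas express the convergence of Euler's method on jet spaces, and they give (ii).

If $\fg$ is transitive, the maps $\Phi^X_s$ with $X_i\in\fg$ show that the classes of points joined by isotopies in $G$ are open, so there is only one class. Conversely, suppose there is only one class. Then the values of $\fg$ form a $G$-invariant distribution, which has constant rank and is involutive by (i). By (ii), isotopies in $G$ move points within its leaves. So $M$ is a single leaf.
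\end{proof}

\subsection{Invariant spaces of vector fields}

In this subsection $X$ is a spanning tuple of class $\cC^{k,\alpha}$, with $2\le k\le\infty$, and $\Gamma\subset\Diff^k(M)$ is the group generated by the flows of the $X_i$. The operator
$$\Delta_XY:=\sum_i\,[X_i,[X_i,Y]]$$
on vector fields has scalar principal part $\sum_iX_i^aX_i^b\,\p_a\p_b$ and lower order coefficients of class $\cC^{k-2,\alpha}$. It is thus strongly elliptic. With domain $W^{2,2}$, it generates a strongly continuous semigroup $e^{t\Delta_X}$ on $L^2(TM)$.

\begin{lemma}\label{inv}
Let $\fv$ be a $\Gamma$-invariant linear space of $\cC^{k-1}$-vector fields, and $\cV$ its closure in $L^2(TM)$.
\begin{itemize}
\item[i)] For $1\le l\le k-1$, every element of $\cV$ of class $\cC^l$ is a $\cC^l$-limit of elements of $\fv$.
\item[ii)] $e^{t\Delta_X}\cV\subset\cV$ for all $t\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
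(i) Let $\rho_\e$ be a smooth probability density supported in $(-\e,\e)^N$, and set
$$S_\e Y(x):=\int\rho_\e(s)\,\big((\Phi^X_s)^*Y\big)(x)\,ds=\int\rho_\e(s)\,(d_x\Phi^X_s)^{-1}\,Y\big(\Phi^X_s(x)\big)\,ds .$$
If $Y$ is of class $\cC^l$ with $l\le k-1$, then $s\mapsto(\Phi^X_s)^*Y$ is continuous with values in $\cC^l(TM)$. Hence $S_\e Y\to Y$ in $\cC^l$ as $\e\to0$. For the same reason, $S_\e$ maps $\fv$ into its $\cC^{k-1}$-closure.

Near any given point we can split $s=(s',s'')$, with $s'\in\bR^m$, so that $s'\mapsto y=\Phi^X_s(x)$ is an open embedding for small $s$. This map is of class $\cC^k$ jointly in $(s,x)$. Substituting $y$ for $s'$ and integrating over $s''$, we see that for small $\e$ the operator $S_\e$ has an integral kernel of class $\cC^{k-1}$. So $S_\e:L^2\to\cC^{k-1}$ is continuous, and it maps all of $\cV$ into the $\cC^{k-1}$-closure of $\fv$. Letting $\e\to0$ gives (i).

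(ii) The operators $U_i(s):=\exp(sX_i)^*$ form a strongly continuous group on $L^2(TM)$ that preserves $\cV$. Its generator $A_i$ is the closure of $[X_i,\cdot\,]$ defined on $W^{1,2}$. Put
$$P_i(\tau):=\frac1{\sqrt{4\pi\tau}}\int_{\bR}e^{-s^2/4\tau}\,U_i(s)\,ds .$$
Then $P_i(\tau)$ preserves $\cV$, and $\p_\tau P_i(\tau)Y=A_i^2P_i(\tau)Y$ for $Y$ in the domain of $A_i^2$. Integration by parts gives $|\langle A_iY,Z\rangle+\langle Y,A_iZ\rangle|\le c\|Y\|\|Z\|$. Therefore
$$\langle A_i^2Y,Y\rangle\le-\|A_iY\|^2+c\|A_iY\|\|Y\|\le\tfrac{c^2}4\|Y\|^2,$$
and so $\|P_i(\tau)\|\le e^{c^2\tau/4}$. Thus $P(\tau):=P_1(\tau)\cdots P_N(\tau)$ satisfies $\|P(\tau)\|\le e^{Nc^2\tau/4}$, and $\tau^{-1}(P(\tau)Y-Y)\to\Delta_XY$ as $\tau\to0$ for all $Y\in W^{2,2}$. By Chernoff's product formula \cite[Sec.~III.5]{EN}, $P(t/n)^n$ converges strongly to $e^{t\Delta_X}$. This proves (ii).
\end{proof}

We say that a closed subspace $\cE\subset L^2(TM)$ is \emph{admissible for $X$} if it contains the $X_i$, is invariant under $e^{t\Delta_X}$, and contains the bracket of any two of its elements of class $\cC^1$.

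\begin{lemma}\label{adm}
Let $\fe$ be the linear span of the fields $h_*X_j$, with $h\in\Gamma$ and $1\le j\le N$, and let $\cE$ be its closure in $L^2(TM)$. Then $\cE$ is admissible for $X$. The flow of every element of $\cE$ of class $\cC^{k-1}$ lies in the closure of $\Gamma$ in $\Diff^{k-1}(M)$.
\end{lemma}

\begin{proof}
The space $\fe$ is $\Gamma$-invariant, so Lemma \ref{inv} applies to it. The flow of $Y=h_*X_j$ lies in $\Gamma$. Hence, for $Z\in\fe$, the bracket $[Y,Z]$ is the uniform limit of the elements $s^{-1}(\exp(sY)^*Z-Z)$ of $\fe$. So $[\fe,\fe]\subset\cE$, and Lemma \ref{inv}(i) with $l=1$ extends this to all $\cC^1$-elements of $\cE$. The last claim follows from Lemma \ref{inv}(i) and Lemma \ref{liealg}, both with $l=k-1$.
\end{proof}

\section{A heat flow for tuples of vector fields}\label{flow}

Put $\cY_j(X):=\sum_i[X_i,[X_i,X_j]]$. We study \eqref{YM} in the gauged form
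\begin{equation}\label{gauged}
\p_tX_j=\cY_j(X)+[X_j,V],\qquad 1\le j\le N,
\end{equation}
where $V$ is a time-dependent vector field. In coordinates,
\begin{equation}\label{symb}
\cY_j(X)=\sum_iX_i^aX_i^b\,\p_a\p_bX_j-\sum_iX_j^aX_i^b\,\p_a\p_bX_i+\dots,
\end{equation}
where the dots stand for a polynomial in $X$ and $\p X$. We make two choices of $V$ in order to control the second sum. The first keeps the solution inside a given Lie algebra. The second gives a system with analytic coefficients.

\subsection{The flow inside a Lie algebra}

\begin{proposition}\label{inside}
Let $B$ be a spanning tuple of class $\cC^{k,\alpha}$, with $2\le k\le\infty$, and let $\cE$ be admissible for $B$. There exist $\delta,T>0$ with the following property. If $X^o$ is a $\cC^{k,\alpha}$-tuple in $\cE$ with $\|X^o-B\|_{\cC^{2,\alpha}}\le\delta$, then \eqref{gauged} with
$$V=\sum_i\,[B_i,X_i]$$
has a solution $X\in\cP^k_T$ such that $X(0)=X^o$ and each $X(t)$ is a spanning tuple in $\cE$.

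If $B$ is analytic for some compatible analytic structure, then so is $X(t)$ for $t>0$.
\end{proposition}

\begin{proof}
Write $X=B+Y$ and $Y^o=X^o-B$, so that $V=\sum_i[B_i,Y_i]$. The part of the right-hand side of \eqref{gauged} that is linear in $Y$ is
$$\sum_i\Big([B_i,[B_i,Y_j]]+[B_i,[Y_i,B_j]]+[Y_i,[B_i,B_j]]+[B_j,[B_i,Y_i]]\Big).$$
By the Jacobi identity, the second and fourth terms add up to the third. So the equation becomes
\begin{equation}\label{Yeq}
\p_tY_j-\Delta_BY_j=\cY_j(B)+R_j(Y),\qquad R_j(Y):=2\sum_i\,[Y_i,[B_i,B_j]]+Q_j(Y).
\end{equation}
Here $Q_j(Y)$ is a sum of double brackets of components of $B$ and $Y$, each containing at least two components of $Y$.

A double bracket is a sum of products of its three entries, carrying two derivatives in total. Hence each product in $R(Y)$ has a factor coming from $Y$ that carries at most one derivative. Likewise, whenever a factor $Y-Y'$ carries two derivatives in $R(Y)-R(Y')$, it is multiplied by an undifferentiated factor $Y$ or $Y'$. So for $\|Y\|_{\cP^2_T},\|Y'\|_{\cP^2_T}\le\varrho$ we have
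\begin{align*}
\|R(Y)\|_{\cP^0_T}&\le C_\varrho|Y|_T,\\
\|R(Y)-R(Y')\|_{\cP^0_T}&\le C_\varrho\Big(|Y-Y'|_T+\big(|Y|_T+|Y'|_T\big)\|Y-Y'\|_{\cP^2_T}\Big).
\end{align*}
Let $K\ge1$ be the constant of Theorem \ref{schauder}(i) for $\Delta_B$ and $l=0$. Put $\varrho:=K(\|\cY(B)\|_{\cC^{0,\alpha}}+2)$ and, for $\delta\le1$,
$$\mathcal B:=\big\{Y\in\cP^2_T:\ Y(0)=Y^o,\ \|Y\|_{\cP^2_T}\le\varrho,\ Y_j(t)\in\cE\text{ for all }j,t\big\}.$$
This set is closed, and it contains the constant path $Y^o$. Applying \eqref{interp} to $Y-Y^o$ and to $Y-Y'$, and enlarging $C_\varrho$, we get for $Y,Y'\in\mathcal B$
\begin{align*}
|Y|_T+\|R(Y)\|_{\cP^0_T}&\le C_\varrho\big(\delta+T^{\alpha/2}\big),\\
\|R(Y)-R(Y')\|_{\cP^0_T}&\le C_\varrho\big(\delta+T^{\alpha/2}\big)\|Y-Y'\|_{\cP^2_T}.
\end{align*}

For $Y\in\mathcal B$, let $\Psi(Y)\in\cP^2_T$ be the solution $Z$ of $\p_tZ-\Delta_BZ=\cY(B)+R(Y)$ with $Z(0)=Y^o$. The right-hand side consists of double brackets of $\cC^2$-elements of $\cE$, so it takes values in $\cE$. By Duhamel's formula
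$$Z(t)=e^{t\Delta_B}Y^o+\int_0^te^{(t-s)\Delta_B}\big(\cY(B)+R(Y(s))\big)\,ds ,$$
the same is true of $Z$. If $\delta$ and $T$ are so small that $KC_\varrho(\delta+T^{\alpha/2})\le\frac12$, then $\Psi$ maps $\mathcal B$ to itself and is a contraction. Its fixed point solves \eqref{Yeq}.

Decreasing $\delta$ and $T$, we make $X(t)$ as $\cC^0$-close to $B$ as we like. In particular it is spanning. By \eqref{symb}, the system solved by $X$ has the form \eqref{sys}, with principal symbol
$$(v_j)\longmapsto\Big(\sum_i\xi(X_i)^2\,v_j-\xi(X_j)\sum_i\xi(X_i-B_i)\,v_i\Big),\qquad v_j\in T_xM .$$
It is therefore strongly parabolic along $X$. It is polynomial in $X$ and its derivatives, with coefficients involving at most two derivatives of $B$. So $X\in\cP^k_T$ by Theorem \ref{schauder}(ii), and the last claim follows from Lemma \ref{analytic}.
\end{proof}

\subsection{The analytic gauge}

For a tuple $X$ put $U(X):=\sum_i\nabla_{X_i}X_i$. The second order part of $[X_j,U(X)]$ is $\sum_iX_j^aX_i^b\p_a\p_bX_i$, which cancels the second sum in \eqref{symb}. Hence the system
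\begin{equation}\label{deturck}
\p_t\wt X_j=\cY_j(\wt X)+[\wt X_j,U(\wt X)]
\end{equation}
has scalar principal part $\sum_i\wt X_i^a\wt X_i^b\p_a\p_b$, and it is strongly parabolic along spanning tuples. It is polynomial, with $\cA_o$-analytic coefficients. By Theorem \ref{schauder} and Lemma \ref{analytic}, a spanning solution of \eqref{deturck} of class $\cP^2$ is determined by its initial value, and is $\cA_o$-analytic for $t>0$.

\begin{proposition}\label{gauge}
Let $2\le k\le\infty$, and let $X\in\cP^k_T$ be a spanning solution of \eqref{gauged} with $V\in\cP^{k-1}_T$. After decreasing $T$, there is an isotopy $\psi_t$ of class $\cP^{k+1}_T$ with $\psi_0=\Id$ such that $\wt X(t):=(\psi_t)_*X(t)$ solves \eqref{deturck}. The velocity of $\psi_t$ is $U(\wt X)-(\psi_t)_*V$.
\end{proposition}

\begin{proof}
Consider the equation
\begin{equation}\label{hmf}
\p_t\psi=\sum_i\nabla_{X_i}\big(d\psi(X_i)\big)-d\psi(V),\qquad\psi_0=\Id,
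\end{equation}
for maps $\psi_t:M\to M$, where $\nabla$ is pulled back to $\psi_t^*TM$. Write $\psi_t(x)$ as the Riemannian exponential of a small vector $w(t,x)\in T_xM$. Then \eqref{hmf} takes the form
$$\p_tw=\sum_iX_i^aX_i^b\,\p_a\p_bw+F(t,x,w,\p w),\qquad w(0)=0 .$$
The function $F$ is smooth in $(w,\p w)$. It depends on $(t,x)$ through $X$, $\p X$, $V$ and smooth data, so it is of class $\cP^{k-1}$ in these variables. By Theorem \ref{schauder}(ii) there is a solution of class $\cP^{k+1}$ for a short time, and $\psi_t$ is a diffeomorphism for small $t$.

The tuple $\wt X=\psi_*X$ is of class $\cP^k$. Equation \eqref{hmf} says that the velocity of $\psi_t$ is $W=U(\wt X)-\psi_*V$. Since push-forward preserves brackets,
$$\p_t\wt X_j=\psi_*(\p_tX_j)+[\wt X_j,W]=\cY_j(\wt X)+[\wt X_j,\psi_*V+W],$$
and this is \eqref{deturck}.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{proofAB}

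\begin{proof}[Proof of Theorem \ref{B}]
By compactness, the given family contains a finite spanning tuple $B$. Let $\cE$ be the space associated with $B$ by Lemma \ref{adm}. Proposition \ref{inside}, with $X^o=B$, gives a spanning solution $X\in\cP^k_T$ of \eqref{gauged} with values in $\cE$ and with $V\in\cP^{k-1}_T$. Let $\psi_t$ be given by Proposition \ref{gauge}, and fix a small $t>0$.

The tuple $(\psi_t)_*X(t)$ is $\cA_o$-analytic. So $X(t)$ is analytic for the structure $\psi_t^*\cA_o$, which is $\cC^{k+1,\alpha}$-compatible. By Lemma \ref{adm}, the flows of the $X_j(t)$ are $\cC^{k-1}$-limits of elements of $G$. Hence they lie in $G$.
\end{proof}

For the rest of this section, $G$ is a closed subgroup of $\Diff^\infty(M)$ with transitive Lie algebra $\fg$, and $\cE$ is the closure of $\fg$ in $L^2(TM)$. By Lemmas \ref{liealg} and \ref{inv}, the smooth elements of $\cE$ belong to $\fg$, and $\cE$ is admissible for every spanning tuple in $\fg$.

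We call a compatible analytic structure \emph{adapted} if $\fg$ contains a spanning tuple that is analytic for it. Adapted structures exist by Theorem \ref{B} with $k=\infty$.

\begin{lemma}\label{dense}
A compatible analytic structure is adapted if and only if the analytic elements of $\fg$ are dense in $\fg$.
\end{lemma}

\begin{proof}
Being spanning is an open condition, so density implies that the structure is adapted. Conversely, let $Z$ be an analytic spanning tuple in $\fg$ and let $Y\in\fg$. The fields $e^{t\Delta_Z}Y$ lie in $\cE$. By Theorem \ref{schauder}(i) they are smooth up to $t=0$, so they belong to $\fg$ and tend to $Y$ in $\cC^\infty$. By Lemma \ref{analytic} they are analytic for $t>0$.
\end{proof}

\begin{proposition}\label{unique}
Let $\cA_1$ and $\cA_2$ be adapted analytic structures. There is a smooth isotopy $g_t$ in $G$, with $g_0=\Id$, such that $g_t:(M,\cA_2)\to(M,\cA_1)$ is an analytic diffeomorphism for all small $t>0$.
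\end{proposition}

\begin{proof}
Let $B^1$ be an $\cA_1$-analytic spanning tuple in $\fg$, and let $\delta$ be given by Proposition \ref{inside} for $B^1$. By Lemma \ref{dense}, there is an $\cA_2$-analytic spanning tuple $B^2$ in $\fg$ with $\|B^2-B^1\|_{\cC^{2,\alpha}}\le\delta$.

For $\nu=1,2$, let $X^\nu$ be the solution given by Proposition \ref{inside} for $B=B^\nu$ and the common initial value $X^o=B^2$. It is smooth, it takes values in $\fg$, and it is $\cA_\nu$-analytic for $t>0$. The field $V^\nu=\sum_i[B^\nu_i,X^\nu_i]$ also takes values in $\fg$. By Lemma \ref{liealg}(ii), the isotopy $\varphi^\nu_t$ with velocity $V^\nu$ and $\varphi^\nu_0=\Id$ lies in $G$.

Let $\psi^\nu_t$ be given by Proposition \ref{gauge}. The tuples $(\psi^1_t)_*X^1(t)$ and $(\psi^2_t)_*X^2(t)$ solve \eqref{deturck} with the same initial value, so they coincide. Call their common value $\wt X(t)$. For both values of $\nu$, the isotopy $\psi^\nu_t\circ\varphi^\nu_t$ has velocity
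$$\big(U(\wt X)-(\psi^\nu_t)_*V^\nu\big)+(\psi^\nu_t)_*V^\nu=U(\wt X).$$
Hence $\psi^1_t\circ\varphi^1_t=\psi^2_t\circ\varphi^2_t$, and so
$$g_t:=(\psi^1_t)^{-1}\circ\psi^2_t=\varphi^1_t\circ(\varphi^2_t)^{-1}\in G,\qquad (g_t)_*X^2(t)=X^1(t).$$

Fix $t>0$ and $x\in M$. The last identity gives
$$g_t\big(\Phi^{X^2(t)}_s(x)\big)=\Phi^{X^1(t)}_s\big(g_t(x)\big).$$
Near $s=0$, the map $s\mapsto\Phi^{X^2(t)}_s(x)$ is an analytic submersion into $(M,\cA_2)$, and the right-hand side is an analytic map into $(M,\cA_1)$. So $g_t$ is analytic near $x$. Being a diffeomorphism, it has an analytic inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\cA$ be an adapted structure. By Lemma \ref{dense}, the analytic elements of $\fg$ are dense in $\fg$. Let $f\in G$. Since $f_*\fg=\fg$, the structure $f_*\cA$ is adapted too. Proposition \ref{unique} gives analytic diffeomorphisms $g_t:(M,f_*\cA)\to(M,\cA)$ in $G$ that tend to $\Id$ as $t\to0$. The elements $g_t\circ f$ of $G$ are then $\cA$-analytic, and they tend to $f$.

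Finally, any structure as in the statement is adapted by Lemma \ref{dense}. So the uniqueness assertion follows from Proposition \ref{unique}.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{proofC}

Let $F^r(M)$ be the bundle of $r$-jets at $0$ of local diffeomorphisms $\bR^m\to M$. It is a principal bundle whose structure group $D^r$ consists of the $r$-jets of local diffeomorphisms of $\bR^m$ fixing $0$, and $\Diff^r(M)$ acts continuously on it. Let $S$ be an analytic manifold with an analytic action of $D^r$. A \emph{geometric structure of order $r$} is a $D^r$-equivariant map $\sigma:F^r(M)\to S$. We make no regularity assumption on $\sigma$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $X$ be a spanning $\cC^{k,\alpha}$-tuple whose flows preserve $\sigma$. Fix a frame $u_o$ over a point $x_o$, and a local right inverse $\tau$ of the submersion $s\mapsto\Phi^X_s(x_o)$ with $\tau(x_o)=0$. Then
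\begin{equation}\label{section}
x\longmapsto\Phi^X_{\tau(x)}\cdot u_o
\end{equation}
is a continuous local section of $F^r(M)$ along which $\sigma$ is constant. By equivariance, $\sigma$ is continuous. As $k-1\ge r$, the stabilizer $G$ of $\sigma$ in $\Diff^{k-1}(M)$ is therefore closed.

Theorem \ref{B} now gives a $\cC^{k+1,\alpha}$-compatible analytic structure and an analytic spanning tuple $Z$ whose flows preserve $\sigma$. Repeat the construction \eqref{section} with $Z$ in place of $X$ and with $\tau$ analytic. We obtain, near every point, an analytic section of $F^r(M)$ along which $\sigma$ is constant. By equivariance, $\sigma$ is analytic.
\end{proof}

The last step of this proof shows more. In the analytic structure of Theorem \ref{A}, all $G$-invariant geometric structures are analytic at the same time. This includes the coefficients of every $G$-invariant differential operator between tensor bundles.

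We now give two consequences that belong entirely to the smooth category. Recall that a smooth involutive subbundle $\mathcal H\subset TM\otimes\bC$ is \emph{locally integrable} if its annihilator is locally spanned by differentials of smooth complex functions. For CR structures this means local embeddability, which can fail in general \cite{Ni}.

\begin{corollary}\label{smooth}
Let $M$ be a closed connected smooth manifold.
\begin{itemize}
\item[i)] A smooth involutive subbundle of $TM\otimes\bC$ is locally integrable if its smooth infinitesimal automorphisms span every tangent space.
\item[ii)] Let $G$ be a closed subgroup of $\Diff^\infty(M)$ with transitive Lie algebra $\fg$, and let $q\ge1$. The rank of the evaluation map $\fg\to T_{x_1}M\oplus\dots\oplus T_{x_q}M$ is maximal on an open dense subset of $M^q$ of full measure.
\end{itemize}
\end{corollary}

\begin{proof}
(i) By Theorem \ref{C}, the subbundle is analytic for a compatible analytic structure. In a complexified chart it extends to a holomorphic involutive distribution. The holomorphic Frobenius Theorem gives first integrals, whose restrictions to $M$ are the required functions.

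(ii) Use the analytic structure of Theorem \ref{A}. Suppose that the rank takes its maximal value $d$ at some point of $M^q$. By density, there are $d$ analytic elements of $\fg$ whose diagonal lifts to $M^q$ are independent at that point. Their exterior product is a nonzero analytic section over the connected manifold $M^q$. So it vanishes only on a closed set of measure zero.
\end{proof}

\begin{remark}
In Theorem \ref{C}, the global vector fields cannot be replaced by local ones if the analytic structure is to be global. Every foliation is locally homogeneous, but by Haefliger's theorem \cite{Hae} the Reeb foliation of $S^3$ is not analytic for any analytic structure.

In Theorem \ref{A}, it is essential that $\fg$ comes from a group. Let $I\subset S^1$ be a proper closed arc, and consider the vector fields $(c+f)\p_x$, where $c\in\bR$ and $f$ is smooth and supported in $I$. They form a closed transitive Lie algebra of infinite dimension. Any two of them are proportional outside $I$. So, for any analytic structure on $S^1$, the analytic ones span a space of dimension at most one.
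\end{remark}

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem{Ba} S. Bando, \emph{Real analyticity of solutions of Hamilton's equation}, Math. Z. \textbf{195} (1987), 93--97.

\bibitem{DT} D. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. \textbf{18} (1983), 157--162.

\bibitem{Do} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985), 1--26.

\bibitem{Ei} S. D. Eidelman, \emph{Parabolic systems}, North-Holland, 1969.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{Fr} A. Friedman, \emph{On the regularity of the solutions of non-linear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. \textbf{7} (1958), 43--59.

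\bibitem{Ga} L. G\aa rding, \emph{Note on continuous representations of Lie groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947), 331--332.

\bibitem{Gle} A. M. Gleason, \emph{Groups without small subgroups}, Ann. of Math. \textbf{56} (1952), 193--212.

\bibitem{Go} I. Goldbring, \emph{Hilbert's fifth problem for local groups}, Ann. of Math. \textbf{172} (2010), 1269--1314.

\bibitem{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{GS} V. Guillemin and S. Sternberg, \emph{The Lewy counterexample and the local equivalence problem for $G$-structures}, J. Differential Geom. \textbf{1} (1967), 127--131.

\bibitem{Hae} A. Haefliger, \emph{Structures feuillet\'ees et cohomologie \`a valeur dans un faisceau de groupo\"ides}, Comment. Math. Helv. \textbf{32} (1958), 248--329.

\bibitem{Ham} R. S. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995, 7--136.

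\bibitem{Hil} D. Hilbert, \emph{Mathematical problems}, Bull. Amer. Math. Soc. \textbf{8} (1902), 437--479.

\bibitem{KL} F. Kutzschebauch and F. Loose, \emph{Real analytic structures on a symplectic manifold}, Proc. Amer. Math. Soc. \textbf{128} (2000), 3009--3016.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasi-linear equations of parabol type}, Amer. Math. Soc., 1968.

\bibitem{LN} N. Lebedeva and A. Nepechiy, \emph{Locally homogeneous $\cC^0$-Riemannian manifolds}, Transform. Groups (2023), arXiv:2007.11917.

\bibitem{Mal} B. Malgrange, \emph{\'Equations de Lie I, II}, J. Differential Geom. \textbf{6} (1972), 503--522, and \textbf{7} (1972), 117--141.

\bibitem{MN} L. J. Mason and E. T. Newman, \emph{A connection between the Einstein and Yang--Mills equations}, Comm. Math. Phys. \textbf{121} (1989), 659--668.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Small subgroups of finite-dimensional groups}, Ann. of Math. \textbf{56} (1952), 213--241.

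\bibitem{MS} S. B. Myers and N. E. Steenrod, \emph{The group of isometries of a Riemannian manifold}, Ann. of Math. \textbf{40} (1939), 400--416.

\bibitem{Ne} E. Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959), 572--615.

\bibitem{Ni} L. Nirenberg, \emph{On a question of Hans Lewy}, Russian Math. Surveys \textbf{29} (1974), 251--262.

\bibitem{OAI} OpenAI, \emph{The Hilbert--Smith conjecture in every finite dimension}, preprint (2026), github.com/openai/math.

\bibitem{Ped} F. Pediconi, \emph{A local version of the Myers--Steenrod Theorem}, arXiv:1906.02988.

\bibitem{Sch} F. Schur, \emph{\"Uber den analytischen Charakter der eine endliche continuirliche Transformationsgruppe darstellenden Functionen}, Math. Ann. \textbf{41} (1893), 509--538.

\bibitem{Wh} H. Whitney, \emph{Differentiable manifolds}, Ann. of Math. \textbf{37} (1936), 645--680.

\end{thebibliography}

\end{document}
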